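# Total colouring with Δ + 3 colours

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of sufficiently large maximum degree Δ has a total colouring with Δ + 3 colours. This is one more than the Total Colouring Conjecture predicts, and it settles the Weak Total Colouring Conjecture for large Δ. The best previous bound, due to Molloy and Reed (1998), was Δ + 10²⁶. We also prove the Total Colouring Conjecture itself for graphs of large maximum degree with no 4-cycle, and so for those of girth at least five.

## 1. Introduction

Graphs are finite and simple. A *total colouring* colours the vertices and edges of a graph so that adjacent or incident objects receive different colours. The least possible number of colours is $\chi''(G)$. Clearly $\chi''(G)\ge\Delta+1$, where $\Delta$ is the maximum degree. The Total Colouring Conjecture of Behzad [2] and Vizing [20] asserts that $\chi''(G)\le\Delta+2$. The assertion $\chi''(G)\le \Delta+3$, which would follow from the List Edge Colouring Conjecture, is known as the Weak Total Colouring Conjecture [1].

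**Previous results.** For large $\Delta$, Hind, Molloy and Reed [11] proved $\chi''\le\Delta+\operatorname{polylog}\Delta$, and Molloy and Reed [18] proved $\chi''\le\Delta+10^{26}$. They did not optimise the constant, but theirs has remained the best published general bound (see [3]). The Total Colouring Conjecture is known for various very dense graphs [3, 9, 10], and the weak conjecture is known for 5-colourable graphs [1].

More is known fractionally. Kilakos and Reed [16] proved the fractional bound $\Delta+2$. Kaiser, King and Král' [12] and Kardoš, Král' and Sereni [13] showed that the fractional total chromatic number tends to $\Delta+1$ as the girth grows. For integral colourings, a theorem of Kostochka [17] gives $\chi''\le\Delta+3$ when the girth is at least $8\Delta(\ln\Delta+1.1)$.

**New results.** There is an absolute constant $\Delta_0$ for which the following hold.

**Theorem 1.** *Every graph of maximum degree $\Delta\ge\Delta_0$ satisfies $\chi''\le\Delta+3$.*

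**Theorem 2.** *Every graph of maximum degree $\Delta\ge\Delta_0$ with no cycle of length 4 satisfies $\chi''\le\Delta+2$.*

Since $\chi''(K_{\Delta,\Delta})=\Delta+2$, Theorem 1 is within one colour of the best possible bound. We do not remove this last colour in general, and we do not compute $\Delta_0$.

**Method.** As in [18], we start from a $(\Delta+1)$-edge-colouring. A vertex $v$ may take colour $\alpha$ if we move its $\alpha$-edge $vw$ to a new colour. Two new colours suffice if the map $v\mapsto w$ is injective and crosses a bipartition. Such a map would have to be a permutation, which leaves no room for a random construction. We create room by spreading out the missing colours with Kempe changes, so that a small proportion of the vertices can use their own missing colour. The edges inside near-cliques are removed at the start and coloured at the end by a design theorem of Keevash. For Theorem 2 we use a local switch in which each edge of the new colour serves both of its ends.

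The semi-random method, equalising coin flips, sparse–dense decompositions and the use of repeated colours in neighbourhoods are standard; see [19]. Our notion of friends follows [7]. The process in Section 7 is a conflict-free matching process in the spirit of [4, 6].

## 2. Tools

We use Vizing's theorem, the Lovász Local Lemma and the following two results.

**Theorem 2.1 (Keevash).** *There is $\varepsilon_0>0$ such that the following holds for large $k$. Let $F$ be a graph with $(1\pm\varepsilon_0)k$ vertices, and let $\Lambda(v)\subseteq[k]$ for each vertex $v$. Suppose that $d_F(v)=|\Lambda(v)|\ge(1-\varepsilon_0)k$ for all $v$. Suppose also that each colour lies in an even number, at least $(1-\varepsilon_0)k$, of the sets $\Lambda(v)$. Then $F$ has a proper edge-colouring in which the set of colours at each $v$ is $\Lambda(v)$.*

This is the generalised partite decomposition theorem [14, Theorem 3.2] (a case of [15, Theorem 7.8]) for a triangle with vertex partition $(\{1,2\},\{3\})$. To see this, add the vertex set $[k]$ to $F$ and join each $v$ to $\Lambda(v)$. The required colouring is a decomposition into triangles with exactly one vertex in $[k]$. The divisibility conditions are that $\sum_v|\Lambda(v)|=2|E(F)|$, that $d_F(v)=|\Lambda(v)|$, and that each colour has even degree. Typicality holds with error $O(\varepsilon_0)$, because each vertex misses only $O(\varepsilon_0k)$ of its permitted neighbours.

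**Theorem 2.2 (Haxell [8]).** *If the vertex set of a graph of maximum degree at most $d\ge 1$ is partitioned into classes of size at least $2d$, then some independent set meets every class.*

**Parameters.** Fix
$$\beta=\min\{\varepsilon_0/12,\,10^{-3}\},\qquad \varepsilon=10^{-9}\beta,\qquad \sigma=\varepsilon^2/2000 .$$
Throughout, $\Delta$ is large, and asymptotic notation refers to $\Delta\to\infty$, uniformly in the graph. Put
$$k=\Delta+1,\quad \ell=\ln\Delta,\quad L=\ell^4,\quad \delta=\ell^{-5},\quad \eta=\ell^{-6},\quad\theta=\Delta^{-1/100},$$
$$q_j=(1-\theta)^j,\qquad \xi_j=\Delta^{-1/200}(1+7\theta)^j .$$
Let $J$ be least with $q_J\le\eta$. Then $J\le\ell/\theta$. For $j\le J$ we have $q_j=\Delta^{-o(1)}$, $\xi_j\le\Delta^{-1/200}q_j^{-7}=o(1)$ and $\theta=o(\xi_j)$.

**Concentration.** Let $X$ be a function of independent random variables. Suppose that changing the $i$th variable changes $X$ by at most $c_i\le b$, and that this variable takes some fixed value with probability at least $1-p_i$. (One may always take $p_i=1$.) Freedman's inequality [5], applied to the Doob martingale, gives
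$$\mathbb P(|X-\mathbb EX|\ge t)\le2\exp\Big(-\frac{t^2}{2\sum_i p_ic_i^2+2bt/3}\Big).\tag{1}$$
If indicators $I_1,I_2,\dots$ have conditional means $\pi_1,\pi_2,\dots$ given the past, then $2^{-\sum I_i}e^{\sum\pi_i/2}$ is a supermartingale. Hence
$$\mathbb P\Big(\sum\pi_i\ge\mu\ \text{ and }\ \sum I_i\le\mu/2\Big)\le e^{-\mu/8}.\tag{2}$$

Call a probability *negligible* if it is $\Delta^{-\omega(1)}$. From Section 4 on, each experiment consists of independent variables located at the vertices of a graph of maximum degree at most $2\Delta$. There are $\Delta^{O(1)}$ bad events per vertex, each determined by the variables within bounded distance. If their probabilities are negligible, the Local Lemma gives an outcome avoiding them all.

**Lemma 2.3.** *Activate the vertices of a graph of maximum degree at most $m$ independently with probability $p$, and let $\mathcal X$ be a vertex set. Suppose $m,|\mathcal X|\le\Delta^{O(1)}$, $pm\le1$ and $p^2m|\mathcal X|\le\theta^{7/4}\Delta$. Then, except with negligible probability, at most $\theta^{3/2}\Delta$ active vertices of $\mathcal X$ have an active neighbour.*

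*Proof.* Put $\mu=\theta^{7/4}\Delta$ and $t=\lceil6\mu\rceil$. The probability that there are $t$ disjoint edges meeting $\mathcal X$ with all ends active is at most $\mu^t/t!$, which is negligible. So is the probability that some vertex of $\mathcal X\cup N(\mathcal X)$ has more than $\ell^2$ active neighbours. If neither happens, a maximal set of such disjoint edges shows that the count is at most $2t(\ell^2+1)\le\theta^{3/2}\Delta$. ∎

Note that $J\theta^{3/2}\Delta=o(\eta\Delta)$.

## 3. Spreading the missing colours

A colour is *missing* at a vertex if no incident edge has that colour.

**Lemma 3.1.** *Let $G$ and $\Gamma$ be graphs of maximum degree at most $\Delta$ on the same vertex set. Let $\mathcal S$ be a family of vertex sets of size at most $2\Delta$, with each vertex in at most two of them. Then there are a proper edge-colouring $\varphi:E(G)\to[k]$ and a colour $h(v)$ missing at each vertex $v$ such that, for every colour $\alpha$:*

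*(i) every vertex has at most $L$ neighbours $u$ in $\Gamma$ with $h(u)=\alpha$;*

*(ii) in each $S\in\mathcal S$, at most $L+\frac{10}{k}\sum_{v\in S}d_G(v)$ vertices meet an edge of colour $\alpha$.*

*Proof.* Start with any $\varphi$ and $h$ given by Vizing's theorem. Regard each count in (i) or (ii) as a function $n(\alpha)$ of the colour, and call it a *statistic*.

Fix some disjoint pairs of colours. For each pair $\{\alpha,\alpha'\}$, consider the components, including isolated vertices, of the spanning subgraph formed by the edges of these two colours. Flip each component independently with probability $1/2$: exchange $\alpha$ and $\alpha'$ on its edges and in the $h$-values of its vertices. The colouring stays proper, and $h(v)$ stays missing at $v$.

For any statistic, the average $a=(n(\alpha)+n(\alpha'))/2$ is preserved, and by symmetry it is the expected new value of $n(\alpha)$. Only vertices contributing to exactly one of $n(\alpha),n(\alpha')$ matter, and each of these is isolated or is an end of a path component. Thus at most $\min\{2a,2\Delta\}$ flips matter, each with effect at most 2. By (1), a deviation of $a/\ell+100\ell^2$ has probability at most $2\Delta^{-12}$. Each flip matters to at most $2(\Delta+2)$ statistics. By the Local Lemma, we can make both new values at most
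$$(1+1/\ell)a+100\ell^2$$
for all statistics and all the pairs simultaneously.

Let $m=\lfloor\log_2k\rfloor$. Identify a set of $2^m$ colours with $\{0,1\}^m$, and perform this operation once for each coordinate, pairing the colours that differ only in that coordinate. The total $T=\sum_\alpha n(\alpha)$ never changes. Afterwards each of these $2^m$ colours satisfies
$$n(\alpha)\le(1+1/\ell)^m\big(T/2^m+100m\ell^2\big)\le10T/k+L/2 .$$
Do this for the first $2^m$ colours and then for the last $2^m$ colours. The bound now holds for every colour. Finally, $T\le\Delta$ in (i) and $T=\sum_{v\in S}d_G(v)$ in (ii). ∎

## 4. Frames and the reservoir

A *frame* consists of a $\Delta$-regular graph $H$, a proper edge-colouring $\varphi:E(H)\to[k]$, and a graph $\Gamma$ of maximum degree at most $\Delta$ on the same vertex set $V$. We require Lemma 3.1(i) to hold, where $h(v)$ is the unique colour missing at $v$. A *neighbourhood* means a set $N_H(x)$ or $N_\Gamma(x)$. Distances for the Local Lemma are measured in $H\cup\Gamma$.

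Let $\tau_\alpha v$ be the other end of the $\alpha$-edge at $v$, with $\tau_\alpha v=v$ if $\alpha=h(v)$. Each $\tau_\alpha$ is an involution of $V$. An *option* is a pair $(v,\alpha)$ with $\alpha\ne h(v)$. Its *tail* is $v$, its *head* is $\tau_\alpha v$, and its *edge* joins them.

Fix a partition $[k]=P\cup Q$ with $|Q|=\lceil\sigma\Delta\rceil$. The *reservoir experiment* makes the following independent choices.

- Each vertex gets a uniformly random *side* in $\{1,2\}$.
- Each vertex joins a set $R$ with probability $\delta$.
- Each option tosses a coin.

An option is *crossing* if its head and tail are on different sides. The option $(v,\alpha)$ is *safe* if its coin succeeds and no $u\in N_\Gamma(v)\cap R$ has $h(u)=\alpha$. The second condition fails with probability at most $\delta L=1/\ell$. We bias the coin so that each option is safe with probability exactly $1-1/\ell$.

For a fixed option $(v,\alpha)$, the events "crossing", "safe", "tail in $R$" and "head in $R$" are independent, since neither end has missing colour $\alpha$.

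Fix a vertex $v$ and a set of colours. Consider the options in these colours with tail $v$, or those with head $v$. Count the ones satisfying prescribed conditions on crossing, on safety, and on whether the other end is in $R$. Given the side of $v$, the count depends on $O(L\Delta)$ variables. Each has effect at most 2: whether $y\in R$ matters only to the option with other end $y$ and to the option of colour $h(y)$. By (1), except with negligible probability,
$$\text{such a count is within $\Delta^{0.6}$ of its mean.}\tag{3}$$

Let $R^*$ be the set of $v\in R$ that have a $\Gamma$-neighbour $u\in R$ with $h(u)=h(v)$. The number of vertices of $R^*$ in a neighbourhood has mean at most $\delta^2L\Delta=\eta\Delta$. It depends on $O(L\Delta)$ variables, each with effect at most $L+1$. So each instance of the following fails with negligible probability.

**(R1)** Each vertex is the tail of at least $\sigma\delta\Delta/3$ safe crossing options with colour in $Q$ and head in $R$.

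**(R2)** Each neighbourhood contains at most $2\eta\Delta$ vertices of $R^*$.

**Lemma 4.1.** *Assume (R1) and (R2). Let $U\subseteq V\setminus R$ have at most $2\eta\Delta$ vertices in each neighbourhood. Then for each $v\in U\cup R^*$ we can choose a safe crossing option with tail $v$ and colour in $Q$, so that the heads are distinct vertices of $R\setminus R^*$ and $\Gamma$-adjacent tails get different colours.*

*Proof.* Each such $v$ has at least $\sigma\delta\Delta/3-2\eta\Delta\ge16\eta\Delta$ suitable options. Each option shares its head with at most $4\eta\Delta$ others. It shares its colour with at most $4\eta\Delta$ options at $\Gamma$-adjacent tails. Apply Theorem 2.2. ∎

## 5. Frames without dense vertices

Two adjacent vertices of $\Gamma$ are *friends* if they have at least $(1-\varepsilon)\Delta$ common neighbours in $\Gamma$. Write $\operatorname{Fr}(v)$ for the set of friends of $v$. Call $v$ *dense* if $|\operatorname{Fr}(v)|\ge(1-\varepsilon)\Delta$.

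**Proposition 5.1.** *Let $(H,\varphi,\Gamma)$ be a frame with no dense vertex. Suppose that for some vertices $u$ we are given disjoint sets $X_u,Y_u\subseteq N_\Gamma(u)$ with*
$$|X_u|\ge\Delta^{1/3},\qquad |Y_u\setminus N_\Gamma(x)|\ge\beta\Delta/3\quad\text{for all }x\in X_u .$$
*Then there are a proper colouring $c:V\to[k]$ of $\Gamma$ and a proper edge-colouring of $H$, obtained from $\varphi$ by recolouring some edges with $k+1$ and $k+2$, such that:*

*(a) $c(v)$ is missing at $v$, for every $v$;*

*(b) for each given $u$, at least $10^{-6}\beta|X_u|$ vertices of $X_u$ have a colour that also occurs on $Y_u$.*

We first construct a local random independent set that slightly beats the greedy density.

**Lemma 5.2.** *Let $D$ be a large integer and $F$ a graph of maximum degree at most $D$. Suppose each vertex has at most $(1-\varepsilon/2)D$ neighbours with which it has more than $(1-\varepsilon/2)D$ common neighbours. Then there is a random independent set $T$, in which membership is determined by independent variables within bounded distance, such that:*

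*(i) $T$ is contained in a set of "active" vertices, chosen independently with probability $(\ln D)/D$;*

*(ii) $(1+2\sigma)/D\le\mathbb P(v\in T)\le2/D$ for every $v$;*

*(iii) if $\Pi$ is a set of non-adjacent pairs inside a set $S$ of at most $D$ vertices, then $T$ contains a pair of $\Pi$ with probability at least $|\Pi|/(21D^2)$.*

*Proof.* Attach new leaves to bring the degree of every original vertex up to $D$. Then attach further leaves to bring the degrees of those new vertices up to $D$. Give all vertices independent uniform labels $t_v\in[0,1]$. Call $v$ active if $t_v\le(\ln D)/D$, and a *minimum* if its label is smaller than those of all its neighbours.

Put an active original vertex $v$ in $T$ if either $v$ is a minimum, or $v$ has exactly one neighbour of smaller label and that neighbour is adjacent to a minimum.

Suppose $v,v'\in T$ are adjacent with $t_{v'}<t_v$. Then $v'$ is adjacent to a minimum $z$. So $z$ is the unique smaller neighbour of $v'$, and $z$ is itself adjacent to a minimum. This is impossible, so $T$ is independent.

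A vertex of $T$ has at most one smaller neighbour, which gives the upper bound in (ii). An original vertex $v$ is an active minimum with probability $(1-o(1))/D$. There are at least $(\varepsilon D/2)(\varepsilon D/2-1)$ paths $vuz$ with $z\notin N[v]$. For each, consider the event that $t_z<t_u<t_v\le1/D$ and all other neighbours of $v,u,z$ have labels above $1/D$. Its probability is at least
$$\frac{(1-1/D)^{3D}}{6D^3}\ge\frac1{125D^3}.$$
These events are disjoint, and each puts $v$ in $T$ without making it a minimum. Hence $\mathbb P(v\in T)\ge(1+\varepsilon^2/500-o(1))/D$, which proves (ii).

For $\{x,y\}\in\Pi$, consider the event that $t_x,t_y\le1/D$ and all other vertices of $S\cup N(x)\cup N(y)$ have labels above $1/D$. These events are disjoint. Each has probability at least $1/(21D^2)$ and puts $x,y$ in $T$. This proves (iii). ∎

### Proof of Proposition 5.1

**Set-up.** Choose disjoint palettes $P_0,\dots,P_{J-1}\subseteq P$ of sizes
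$$b_j=\lfloor(1-\sigma)\theta q_j\Delta\rfloor=\Delta^{0.99-o(1)}.$$
This is possible because $\sum_j\theta q_j\le1$. Run the reservoir experiment.

Give each $v\notin R$ two *tokens*, $v^+$ and $v^-$. Call an option *regular* if it is crossing and has neither end in $R$. The tokens of a regular option $(v,\alpha)$ are $v^+$ and $(\tau_\alpha v)^-$. Each token belongs to at most one option of each colour. Tokens will be used up over $J$ rounds. A regular option is *live* while both its tokens are unused.

We follow certain families of disjoint token sets, called *tests*. All members of a test have the same size $r\in\{1,2\}$.

**(T1)** For a token $z$ and $i<J$: the singletons $\{z'\}$ such that $z,z'$ are the tokens of a safe regular option with colour in $P_i$.

**(T2)** For a colour $\alpha$ and a set $S$: the token pairs of the regular options $(v,\alpha)$ with $v\in S$. Here $S$ is any of $N_\Gamma(u)$, $\operatorname{Fr}(u)$, $N_\Gamma(u)\cap N_\Gamma(u')$ with $uu'\in E(\Gamma)$, or $Y_u\setminus N_\Gamma(x)$ with $x\in X_u$.

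**(T3)** For $S$ a neighbourhood or a set $X_u$: the singletons $\{v^+\}$ with $v\in S\setminus R$.

Write $n_0$ for the size of a test, and put $\lambda=(1-\delta)(1-1/\ell)/2$. By (1), (3) and the Local Lemma, we can fix an outcome satisfying (R1), (R2) and the following:

- $n_0=\lambda b_i\pm2\Delta^{0.6}$ in (T1);
- $n_0=|S|/2+o(\Delta)$ in (T2);
- $|X_u\setminus R|\ge0.9|X_u|$ for each given $u$;
- for each $i$, each vertex is the tail of at most $2b_i/\ell$ unsafe options with colour in $P_i$.

For (T2), note that each variable affects at most two of the options, and that at most $L$ vertices of $S$ miss $\alpha$.

Let $n_j$ be the number of members of a test that have no used token at the start of round $j$. Put $\nu=\max\{n_0,\Delta^{1/3}\}$. For every test we maintain
$$n_j=q_j^{\,r}(n_0\pm\xi_j\nu).\tag{4}$$

**Round $j$.** For $\alpha\in P_j$, let $S_\alpha$ be the set of tails of live options of colour $\alpha$. Put
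$$D=\lceil(1+\sigma/2)q_j^2\Delta/2\rceil,\qquad \rho=\frac{\theta}{q_j\lambda b_j}.$$
By (4), each set $S$ in (T2) satisfies $|S\cap S_\alpha|=q_j^2(|S|/2+o(\Delta))$. As there is no dense vertex, $\Gamma[S_\alpha]$ satisfies the hypotheses of Lemma 5.2. Also
$$\rho D=\frac{1+\sigma/2}{1-\sigma}+o(1)\in[1,1+2\sigma].$$

Independently for each $\alpha\in P_j$, sample the independent set of Lemma 5.2 in $\Gamma[S_\alpha]$. Thin it with independent coins so that each safe live option of colour $\alpha$ is *selected* with probability exactly $\rho$, and no unsafe option is selected. For safe options the retention probability is at least $1/2$.

All tokens of selected options become used. A selected option is *kept* unless it shares a token with a selected option of a smaller colour.

**Maintaining (4).** By (T1), each unused token lies in $(1\pm2\xi_j)\theta/\rho$ safe live options with colour in $P_j$. Let $p=(\ln D)/D=\Delta^{-1+o(1)}$.

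Consider a member of a test with no used token, and the safe live options that meet it. At most one of these options contains two of its tokens. Two options of different colours are both selected with probability $\rho^2$. There are at most $\Delta$ pairs of the same colour, and each such pair is selected with probability at most $p^2$. By the Bonferroni inequalities, the member is hit with probability $r\theta(1\pm2\xi_j)+O(\theta^2)$. Therefore
$$\mathbb E n_{j+1}=(1-\theta)^r(1\pm5\theta\xi_j)\,n_j .$$

The sets of members hit by different colours are independent. At most $2\nu$ options of any one colour meet the test. So a given colour hits something with probability at most $2\nu p$, and it hits more than $\Delta^{0.001}$ members with negligible probability. Replace each hit set larger than this by the empty set. This alters $n_{j+1}$ with negligible probability and alters its mean by $o(1)$. Now (1) applies with $\sum p_ic_i^2\le\nu\Delta^{0.003}$. Except with negligible probability,
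$$|n_{j+1}-\mathbb En_{j+1}|\le\sqrt\nu\,\Delta^{0.01}\le\theta\xi_jq_{j+1}^2\nu .$$
Since $\xi_{j+1}=(1+7\theta)\xi_j$, this gives (4) for $j+1$.

**Waste.** Join two live options with colours in $P_j$ if they share a token. This graph has maximum degree at most $2b_j$, and $pb_j=\theta\Delta^{o(1)}$. At most $\Delta b_j$ of these options have their tail in a given neighbourhood. By Lemma 2.3, except with negligible probability, at most $\theta^{3/2}\Delta$ of them are selected but not kept.

**Repeated colours.** Suppose $q_{j+1}\ge1/2$, and fix a given $u$. Call $\alpha\in P_j$ *successful* if options $(x,\alpha)$ and $(y,\alpha)$ are kept for some $x\in X_u$ and $y\in Y_u$.

Expose the colours in increasing order. Let $\Pi_\alpha$ be the set of $\Gamma$-non-adjacent pairs $(x,y)\in X_u\times Y_u$ whose $\alpha$-options are safe, live, and untouched by the selections of smaller colours. Apply Lemma 5.2(iii) with $S=S_\alpha\cap N_\Gamma(u)$. Allowing for the thinning, the conditional probability that $\alpha$ is successful is at least $|\Pi_\alpha|/(84\Delta^2)$.

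Suppose the relevant tests satisfy (4) at the end of the round. At that time:

- at least $0.4|X_u|$ vertices $x\in X_u$ have $x^+$ unused, by (T3);
- each such $x$ has at least $b_j/5$ safe live options $(x,\alpha)$ with $\alpha\in P_j$, by (T1);
- for each such option, at least $\beta\Delta/30$ vertices $y\in Y_u\setminus N_\Gamma(x)$ have $(y,\alpha)$ live, by (T2).

At most $2|X_u|\Delta b_j/\ell$ of these triples have $(y,\alpha)$ unsafe. Since $b_j\ge\theta\Delta/3$, it follows that
$$\sum_\alpha|\Pi_\alpha|\ge\beta\theta|X_u|\Delta^2/1200 .$$
By (2), except with negligible probability, at least $\beta\theta|X_u|/201600$ colours are successful.

The Local Lemma now gives an outcome of round $j$ in which all these estimates hold.

**Conclusion.** After $J$ rounds, let $U$ be the set of vertices outside $R$ that are not tails of kept options. By (T3) and the bound on waste, $U$ has at most
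$$(1+o(1))\eta\Delta+J\theta^{3/2}\Delta\le2\eta\Delta$$
vertices in each neighbourhood. Choose options for $U\cup R^*$ by Lemma 4.1. Every vertex outside $R\setminus R^*$ is now the tail of exactly one kept or chosen option. Give it the colour of that option, and put $c(v)=h(v)$ for $v\in R\setminus R^*$.

The palettes are disjoint, the tails of the options of any one colour are independent in $\Gamma$, and all these options are safe. Together with the definition of $R^*$, this shows that $c$ is proper on $\Gamma$.

The options are crossing and have distinct heads. So the edges of those with tail on side $i$ form a matching, which we recolour with $k+i$. An edge in both matchings may take either colour. This gives (a).

At least $1/(3\theta)$ rounds have $q_{j+1}\ge1/2$, and different successful colours involve different vertices of $X_u$. This gives (b). ∎

## 6. Proof of Theorem 1

### Step 1: Clusters

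A *core* is a non-empty set of at most $\Delta$ vertices inducing a subgraph of $G$ of minimum degree at least $(1-2\varepsilon)\Delta$. Take a maximal family of disjoint cores. For each core $K^\circ$ in the family, its *cluster* $K\supseteq K^\circ$ is the set of vertices with at least $(1-\beta)\Delta$ neighbours in $K^\circ$.

Clusters are disjoint. At most $2\varepsilon\Delta^2$ edges leave $K^\circ$, so $|K\setminus K^\circ|\le3\varepsilon\Delta$. For $u\in K$, let $e(u)$ be the number of its neighbours outside $K$. Call these neighbours, and the edges to them, *external*. Let $a(u)$ be the number of non-neighbours of $u$ in $K\setminus\{u\}$. Then
$$|K|=(1\pm3\varepsilon)\Delta,\qquad e(u)\le\beta\Delta,\qquad a(u)\le2\beta\Delta,\qquad\sum_{u\in K}e(u)\le3\varepsilon\Delta^2 .$$

Split $K^\circ$ into the vertices with $e(u)\le\Delta^{0.4}$ and those with $e(u)>\Delta^{0.4}$. Let $K^*$ be a part of size at least $|K^\circ|/2$. Call $K$ *tight* if $K^*$ is the first part and *loose* otherwise.

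### Step 2: Vertices to be coloured late

In each cluster, greedily pick disjoint pairs of non-adjacent vertices. Stop when there are $2\lceil2\beta\Delta\rceil$ pairs or no further pair exists. Drop one pair if their number is odd, leaving $2m$ pairs, where $m=m(K)$. Then
$$\sum_{u\in C}a(u)\le(m+\tfrac12)|C|\qquad\text{for all }C\subseteq K\text{ with }|C|\ge\Delta/6.\tag{5}$$
Indeed, either $m\ge2\beta\Delta$, or some $4m+2$ or fewer vertices meet all non-edges of $K$. In the second case $\sum_{u\in K}a(u)\le16\beta(m+\frac12)\Delta$.

Group the $2m$ pairs in twos, and declare a random one of each two *special*. Let $Z$ contain the vertices of all special pairs. Also put each cluster vertex that lies in none of the $2m$ pairs of its cluster into $Z$, independently with probability $1/2$. Every cluster vertex lies in $Z$ with probability $1/2$, and each coin affects at most four vertices.

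If $u\in K^\circ$ and $x\notin K$, then $x$ has at least $(\beta-2\varepsilon)\Delta$ non-neighbours in $N(u)\cap K^\circ$. So by (1) and the Local Lemma, we can fix $Z$ such that every cluster satisfies:

**(Z1)** each $u\in K$ has at least $\Delta/3$ neighbours in $K\cap Z$;

**(Z2)** $|K^*\cap Z|\ge\Delta/5$;

**(Z3)** if $K$ is loose and $u\in K^*$, then the sets
$$X_u=N(u)\setminus(K\cup Z),\qquad Y_u=(N(u)\cap K^\circ)\setminus Z$$
satisfy $|X_u|\ge e(u)/3$ and $|Y_u\setminus N(x)|\ge\beta\Delta/3$ for all $x\in X_u$.

### Step 3: Applying Proposition 5.1

Obtain $G_0$ from $G$ by deleting all edges inside clusters. Obtain $\Gamma$ from $G$ by deleting only the edges inside the sets $K\cap Z$.

We claim that $\Gamma$ has no dense vertex. Suppose $v$ is dense. Each of its friends has at least $(1-2\varepsilon)\Delta$ neighbours in $\operatorname{Fr}(v)$, so $\operatorname{Fr}(v)$ is a core. This core avoids $Z$, since vertices of $Z$ have $\Gamma$-degree at most $2\Delta/3$. By maximality it contains a vertex of one of our cores. That vertex has at least $(1-2\varepsilon)\Delta$ neighbours outside $Z$, contradicting (Z1).

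Apply Lemma 3.1 to $G_0$, $\Gamma$ and the sets $K,K^*$, obtaining $\varphi$ and $h$. For each colour in $[k]$, the edges of that colour meet
$$\text{at most $31\varepsilon\Delta$ vertices of $K$, and at most $11\Delta^{0.4}$ vertices of $K^*$ if $K$ is tight.}\tag{6}$$

To build a frame, take copies of $(G_0,\varphi,\Gamma)$ indexed by $\{0,1\}^k$. Whenever $\alpha\ne h(v)$ is missing at $v$, join by an $\alpha$-edge each two copies of $v$ whose indices differ exactly in coordinate $\alpha$. These edges and the copies of $G_0$ form a simple, properly coloured, $\Delta$-regular graph $H$. Together with the copies of $\Gamma$, it is a frame.

Apply Proposition 5.1 with the copies of the sets in (Z3), restrict to one copy, and uncolour $Z$. We obtain a proper edge-colouring of $G_0$ with colours in $[k+2]$ that still satisfies (6). We also obtain a vertex-colouring $c$ of $G-Z$ that is *valid*: it uses colours in $[k]$, it is proper in $G$, and no vertex shares its colour with an incident edge of $G_0$.

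For $u\in K$, let $r(u)$ be the number of external neighbours of $u$ outside $Z$ whose colour occurs on $K\setminus Z$. With $\kappa=10^{-6}\beta/3$, we have
$$r(u)\ge\kappa e(u)\qquad\text{if $K$ is loose and $u\in K^*$.}\tag{7}$$

### Step 4: Colouring Z

Colour the special pairs one at a time. Give both vertices of a pair in $K$ the same colour, not yet used on $K$, on their external neighbours or on their external edges. This is possible because at most $|K\setminus Z|+m+4\beta\Delta<k$ colours are excluded.

Among the valid extensions of the resulting colouring, take one with the most coloured vertices. Suppose some $v\in K$ is uncoloured.

Every colour in $[k]$ occurs on a neighbour or an external edge of $v$. There are at most $(1+\beta)\Delta$ such objects, so at least $(1-\beta)\Delta$ colours occur on exactly one of them. Hence at least $(1-3\beta)\Delta$ neighbours of $v$ in $K$ have a colour that occurs on no other such object. Let $C$ consist of those among them that lie in $K^*\cap Z$ and in no special pair. By (Z2),
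$$|C|\ge\Delta/5-4\beta\Delta-2m\ge\Delta/6 .$$

Let $s$ be the number of colours in $[k]$ that occur on no vertex of $K$. Since $v$ is uncoloured and there are $m$ special pairs, $s\ge k-|K|+1+m$. Each $u\in K$ satisfies $e(u)\le k-|K|+a(u)$. So (5) gives
$$\sum_{u\in C}e(u)\le(s-\tfrac12)|C|.\tag{8}$$

For each $u\in C$, each of these $s$ colours occurs on an external neighbour or an external edge of $u$. Otherwise we could give that colour to $u$ and give the old colour of $u$ to $v$. At most $e(u)-r(u)$ of the $s$ colours occur on external neighbours of $u$. Therefore, if the edges of any one colour in $[k]$ meet at most $M$ vertices of $K^*$, then
$$s(|C|-M)\le\sum_{u\in C}\big(e(u)-r(u)\big).\tag{9}$$

If $K$ is loose, take $M=31\varepsilon\Delta\le\kappa|C|$. Then (7), (8) and (9) give $s(1-\kappa)\le(1-\kappa)(s-\frac12)$, a contradiction.

If $K$ is tight, take $M=11\Delta^{0.4}$. Then (9) gives $s\le2\Delta^{0.4}$. Now (8) and (9) give $|C|/2\le sM\le22\Delta^{0.8}$, again a contradiction.

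So $c$ extends to a valid colouring of all vertices.

### Step 5: The edges inside a cluster

We treat each cluster $K$ separately. For $i=k+1$ and then $i=k+2$, give colour $i$ to a maximal matching of uncoloured edges of $G[K]$ whose ends both miss $i$. No uncoloured edge joins two vertices of $K$ that still miss $i$, so there are at most $2\beta\Delta+2$ such vertices. Thus all but at most $5\beta\Delta$ vertices of $K$ meet both new colours.

Let $F$ be the graph of uncoloured edges on $K$. It has minimum degree at least $k-2\beta\Delta$. Let $\Lambda(v)$ be the set of colours in $[k]\setminus\{c(v)\}$ missing at $v$. A colour class of $c$ has at most $2\beta\Delta+1$ vertices in $K$. With (6), this shows that each colour is absent from at most $3\beta\Delta$ of the lists $\Lambda(v)$.

Define the *surplus* of $v$ as $|\Lambda(v)|-d_F(v)$. It lies between $0$ and $2\beta\Delta$, and it is at least 2 if $v$ meets both new colours. In particular, at least $0.95\Delta$ vertices have surplus at least 2. We remove all surplus in two stages.

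First, for each colour lying in an odd number of lists, delete it from the list of one vertex of positive surplus. There are at most $k$ deletions, so at least $0.4\Delta$ vertices have positive surplus throughout. One of them always has the required colour in its list.

Now every colour lies in an even number of lists, so the total surplus is even. It is also at least twice the largest surplus. Hence there is a loopless multigraph on $K$ whose degrees are the surpluses. It has at most $1.1\beta\Delta^2$ edges.

Second, for each edge $uv$ of this multigraph in turn, choose a colour in $\Lambda(u)\cap\Lambda(v)$ that has so far been chosen fewer than $3\beta\Delta$ times, and delete it from both lists. Such a colour exists, because $|\Lambda(u)\cap\Lambda(v)|\ge k-4\beta\Delta$ throughout and at most $0.4\Delta$ colours are exhausted.

Now $|\Lambda(v)|=d_F(v)$ for all $v$. Every colour lies in an even number of lists, and in at least $|K|-10\beta\Delta\ge(1-12\beta)k$ of them. Theorem 2.1 colours $F$ from these lists. Doing this in every cluster completes a total colouring of $G$ with $k+2=\Delta+3$ colours. ∎

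## 7. Proof of Theorem 2

We may assume that $G$ is $\Delta$-regular. Otherwise, as in [12], put $m=\sum_v(\Delta-d(v))$ and take an $m$-regular graph of girth at least 5. Replace each of its vertices by a copy of $G$, and attach the $m$ incident edges so as to fill the deficient degrees. This creates no 4-cycle.

By Lemma 3.1, there is a frame with $H=\Gamma=G$.

### Rotors

Take a vertex $x$ and an ordered triple $(\alpha_1,\alpha_2,\alpha_3)$ of distinct colours in $P$, with indices modulo 3. Put
$$y_i=\tau_{\alpha_i}x,\qquad z_i=\tau_{\alpha_{i+1}}y_i .$$
These data form a *rotor* if the seven vertices $x,y_i,z_i$ are distinct. A rotor has eighteen *elements*:

- six *vertices* $y_i,z_i$ (the centre $x$ is not counted);
- six edges $xy_i,\ y_iz_i$;
- six options $(y_i,\alpha_i),\ (z_i,\alpha_{i+1})$.

To *switch* a rotor, recolour each $xy_i$ with $\alpha_{i+1}$ and each $y_iz_i$ with $k+1$. The edge-colouring stays proper, and the set of colours at $x$ is unchanged. Each of the six vertices now misses the colour of its option. The two vertices whose options have colour $\alpha_{i+1}$ are $z_i$ and $y_{i+1}$. They are non-adjacent, since otherwise $xy_iz_iy_{i+1}$ would be a 4-cycle.

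**Lemma 7.1.** *Each $v$ is a vertex of $6|P|^3-O(L\Delta^2)$ rotors.*

*Proof.* The position of $v$ and the triple determine $x$. By symmetry, assume $v=y_1$ or $v=z_1$. We bound the number of triples that fail to give a rotor.

The edges $xy_1$ and $y_1z_1$ exist for all but $O(\Delta)$ pairs $(\alpha_1,\alpha_2)$. Given $\alpha_2$, the vertex $y_1$ is fixed, so $h(x)=\alpha_2$ for at most $L$ values of $\alpha_1$. For the remaining pairs, the edge $xy_2$ exists. All six edges then exist unless $\alpha_3\in\{h(x),h(y_2)\}$ or $h(y_3)=\alpha_1$. This excludes at most $L+2$ values of $\alpha_3$.

When the six edges exist, the vertices $x,y_1,y_2,y_3$ are distinct, and $z_i\notin\{x,y_i,y_{i+1}\}$ because $\varphi$ is proper. The $z_i$ are distinct because there is no 4-cycle. Each of $z_1=y_3$ and $z_2=y_1$ determines $\alpha_3$. So does $z_3=y_2$, since $xy_2$ lies in at most one triangle. ∎

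For a vertex or edge $\omega$, let $\mathcal K(\omega)$ be the set of rotors having $\omega$ as an element. For an option $\omega=(v,\alpha)$, let $\mathcal K(\omega)$ be the set of rotors having an option $(u,\alpha)$ with $u\in N(v)$. Distinct rotors $f,g$ *conflict* if $f\in\mathcal K(\omega)$ for some element $\omega$ of $g$. This relation is symmetric.

Each edge is an element of $O(\Delta^2)$ rotors, and each option of at most $6k^2$. Hence $|\mathcal K(\omega)|\le6k^3$ for every option $\omega$.

**Lemma 7.2.** *If $\omega\ne\omega'$, then $|\mathcal K(\omega)\cap\mathcal K(\omega')|=O(\Delta^{5/2})$.*

*Proof.* This is clear if either is an edge.

The path in a rotor between any two of its vertices uses some colour exactly once. The two vertices, their positions and the other two colours determine this colour. So two vertices give $O(\Delta^2)$ rotors.

A vertex and an option fix a vertex and a colour, leaving $O(\Delta^2)$ rotors. Two options of different colours fix two colours and confine one vertex to a neighbourhood, again leaving $O(\Delta^2)$.

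Finally, consider $(v,\alpha)$ and $(v',\alpha)$. The vertices $v,v'$ have at most one common neighbour $u$, and $O(\Delta^2)$ rotors have the option $(u,\alpha)$. In any other rotor of the intersection, up to exchanging $v$ and $v'$, there is an $i$ with $\alpha_{i+1}=\alpha$, $y_{i+1}\in N(v)$ and $z_i\in N(v')$. Then $xy_i$ is an edge between $\tau_\alpha N(v)$ and $\tau_\alpha N(v')$. A graph on at most $2\Delta$ vertices with no 4-cycle has $O(\Delta^{3/2})$ edges, and there are $O(\Delta)$ choices for the third colour. ∎

### Usable rotors

Run the reservoir experiment, with one further coin for each rotor. A rotor is *usable* if its coin succeeds, its vertices avoid $R$ and its options are safe. The last two conditions hold with probability $1-o(1)$, so we can bias the coin to make each rotor usable with probability exactly $1/2$.

Put $d_0=3|P|^3/(1-\delta)$. Given $v\notin R$, the number of usable rotors in $\mathcal K(v)$ has mean $d_0-O(L\Delta^2)$. Each remaining variable affects $O(\Delta^2)$ of these rotors. In particular, whether $y\in R$ matters only to rotors that have $y$ as a vertex or use the colour $h(y)$. Each rotor depends on $O(L)$ variables, so $\sum c_i^2=O(L\Delta^5)$.

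By (1) and the Local Lemma, fix an outcome satisfying (R1) and (R2) in which every $v\notin R$ is a vertex of $d_0\pm\Delta^{2.6}$ usable rotors.

### Choosing rotors

Initially all edges, all options and all vertices outside $R$ are *alive*. A rotor is alive if it is usable and all its elements are alive. Let $n_j(\omega)$ be the number of alive rotors in $\mathcal K(\omega)$ at the start of round $j$. Put
$$d_j=(1-41\theta)^jd_0,$$
so that $d_j=\Delta^{3-o(1)}$ for $j\le J$. We maintain:

**(I1)** $n_j(v)=(1\pm\xi_j)d_j$ for each alive vertex $v$;

**(I2)** $n_j(\omega)\le3d_j$ for each edge or option $\omega$;

**(I3)** each neighbourhood contains at most $(1+\xi_j)q_j\Delta$ alive vertices.

These hold for $j=0$. For edges, (I2) holds automatically.

In round $j$, activate each alive rotor independently with probability $p=\theta/d_j$. Kill $\omega$ if $\mathcal K(\omega)$ contains an active rotor. Using an extra independent coin for each alive edge or option, raise its probability of being killed to exactly $3\theta$. This is possible by (I2). *Keep* the active rotors that conflict with no other active rotor. No two kept rotors conflict, even if they come from different rounds.

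Fix an alive vertex or an option $\omega$. Let $n'$ be the value that $n_{j+1}(\omega)$ would take if all activations of rotors having $\omega$ as an element were cancelled. If $\omega$ is a vertex that survives the round, then $n_{j+1}(\omega)=n'$. If $\omega$ is an option, then $n_{j+1}(\omega)\le n'$.

Consider an alive rotor in $\mathcal K(\omega)$ in this modified experiment. We use Lemma 7.2 and $p\Delta^{5/2}=o(\theta^2)$. Each of its vertices other than $\omega$ dies with probability $\theta(1\pm\xi_j)+O(\theta^2)$. Each of its twelve edges and options dies with probability $3\theta+O(\theta^2)$. Any two of its elements both die with probability $O(\theta^2)$. So the rotor survives with probability

- $(1-41\theta)(1\pm6\theta\xi_j)$ if $\omega$ is a vertex;
- at most $1-42\theta+7\theta\xi_j$ if $\omega$ is an option.

By Lemma 7.2, each uncancelled activation affects $n'$ by $O(\Delta^{5/2})$. Each extra coin affects it by $O(\Delta^2)$. For each rotor, the activations and coins that would kill it have total probability $O(\theta)$. Thus $\sum p_ic_i=O(\Delta^3)$ and $\sum p_ic_i^2=O(\Delta^{11/2})$. By (1), except with negligible probability,
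$$|n'-\mathbb En'|\le\Delta^{2.8}=o(\theta\xi_jd_j).$$
This gives (I1) and (I2) for $j+1$.

For (I3), each alive vertex survives with probability at most $1-\theta+2\theta\xi_j$. Each activation affects the count by at most 6, and $\sum p_ic_i^2=O(\Delta)$. So a deviation of $\Delta^{0.6}$ has negligible probability, and (I3) follows for $j+1$.

The conflict graph on alive rotors has maximum degree at most $54d_j$. At most $2\Delta d_j$ alive rotors have a vertex in a given neighbourhood. By Lemma 2.3, except with negligible probability, at most $6\theta^{3/2}\Delta$ vertices of that neighbourhood belong to active rotors that are not kept. The Local Lemma gives an outcome of the round satisfying all these estimates.

### Completing the colouring

After $J$ rounds, let $U$ be the set of vertices outside $R$ that are vertices of no kept rotor. It has at most
$$(1+\xi_J)\eta\Delta+6J\theta^{3/2}\Delta\le2\eta\Delta$$
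vertices in each neighbourhood. Choose options for $U\cup R^*$ by Lemma 4.1.

Switch all kept rotors, and recolour the edges of the chosen options with $k+1$. The kept rotors are edge-disjoint and use colours in $P$, whereas the chosen options have colours in $Q$. So these operations involve disjoint sets of edges. The edges of colour $k+1$ form a matching, because the kept rotors have disjoint vertex sets avoiding $U\cup R$, and the chosen options have distinct tails in $U\cup R^*$ and distinct heads in $R\setminus R^*$. Hence the edge-colouring is proper.

Give each vertex of a kept rotor, and each vertex of $U\cup R^*$, the colour of its option. Give each $v\in R\setminus R^*$ the colour $h(v)$. The colour of each vertex is missing at that vertex. Adjacent vertices get different colours, by the absence of conflicts, Lemma 4.1, safety and the definition of $R^*$. This is a total colouring with $k+1=\Delta+2$ colours. ∎
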